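\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\mathrm{Re}\,}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}

\title{Nonlinear stability of composite patterns of fronts,\\ sources and sinks in oscillatory media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
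We study patterns in reaction-diffusion systems on the line that are assembled from finitely many fronts, pulses, sources, sinks and transmission defects. The defects are separated by rest states, wave trains, or rarefaction fans of wave trains of any amplitude. We prove that spectral stability of the individual pieces implies nonlinear stability of the whole pattern up to the first collision, hence for all time if the defects move apart. Perturbations have to be small only locally and modulo phase. They need not be localized, and they may change the wavenumbers. If the incoming perturbation decays in space, then every defect is approached in time at essentially the same rate. The defects are coupled by means of a local maximum principle for the wavenumber, which holds although the system has no comparison principle. As an application we describe, for all time, the growth of a nucleus in the bistable quintic Ginzburg-Landau equation on an open set of complex coefficients.
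\end{abstract}

\section{Introduction}

This paper deals with patterns formed by several coherent structures in parabolic systems
\begin{equation}\label{RD}
u_t=Du_{xx}+Eu_x+f(u),\qquad x\in\R,\ t\ge0,\quad u(x,t)\in\R^n .
\end{equation}
Our guiding example is the quintic complex Ginzburg-Landau equation
\begin{equation}\label{CGL}
U_t=\alpha U_{xx}+G(|U|^2)U,\qquad G(s)=\beta_0+\beta_2s+\beta_4s^2,\quad \Re\alpha>0 .
\end{equation}
Such systems support families of wave trains $p(kx-\omega(k)t;k)$. Formally, a slowly varying wavenumber obeys Whitham's equation
\begin{equation}\label{Whitham}
k_t+c_g(k)k_x=0,\qquad c_g=\omega'.
\end{equation}
Different wave trains and rest states are joined by \emph{defects}, that is, by interfaces which are time-periodic in a moving frame. A defect between two wave trains is a source, a sink or a transmission defect if two, none or one of the adjacent characteristics of \eqref{Whitham} leave it. A front has a rest state on at least one side.

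Since the work of Howard and Kopell \cite{HK}, van Saarloos and Hohenberg \cite{vSH}, and Sandstede and Scheel \cite{SS}, these structures have been viewed as building blocks of the dynamics. Sources emit waves, the waves travel according to \eqref{Whitham}, and sinks absorb them. This picture is a main reason for studying the stability of a single defect. It does not follow from such studies, because neighbouring defects keep influencing each other through the wave train between them, however far apart they are.

Our aim is to justify the picture. Take any finite sequence of spectrally stable, noncharacteristic defects, and join them by stable rest states, stable wave trains, or rarefaction waves of \eqref{Whitham}. Theorem \ref{main} states, roughly, that for every $\theta<1$
\begin{equation}\label{informal}
\begin{gathered}
u(\cdot,0)\text{ is locally $\eps$-close to the pattern, modulo phase}\\
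\Longrightarrow\quad u(\cdot,t)\text{ is locally $\eps^\theta$-close to the pattern, modulo phase,}
\end{gathered}
\end{equation}
until two defects meet. If their speeds increase from left to right, as in the solution of a Riemann problem, then \eqref{informal} holds for all $t\ge0$. No spectral information on the composite pattern is needed. Theorem \ref{conv} adds convergence near every defect. An incoming perturbation of size $|x|^{-m}$ gives convergence of the profiles at every rate $t^{-m'}$ with $m'<m$, and asymptotic positions and phases exist if $m>1$. Corollary \ref{cor} is an application to \eqref{CGL} in which all hypotheses are verified.

Let us compare this with earlier work. Single defects have been treated type by type and for localized perturbations: sinks in \cite{Kap,SS,DSSS}, transmission defects in \cite{GSU}, and sources, for Gaussian perturbations, in \cite{BNSZ1,BNSZ2}. The starting point of the present work is the paper \cite{BD} by Beyn and D\"oding. They consider one front of a Ginzburg-Landau equation which absorbs a homogeneous oscillation. For perturbations in a Sobolev space with an algebraic weight of order greater than $9$ they prove convergence with asymptotic phase, in weighted norms on the whole line. Avery, Carter and de Rijk \cite{ACR} recently treated pushed pattern-forming fronts. They name a theory of sources under nonlocalized perturbations and large phase modulations as a future goal. Such a theory is the case of one source in our theorems.

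For wave trains without defects, the diffusive stability theory of \cite{Schn} has been extended to phase offsets \cite{SSSU,IS} and to bounded perturbations and modulations \cite{dR,AdR}. Different wavenumbers at $\pm\infty$ are treated for the real Ginzburg-Landau equation in \cite{GM}. Weak shocks, and the validity of \eqref{Whitham} on long finite time intervals, are studied in \cite{DSSS}. For superpositions there is a well developed theory when the background is an exponentially stable rest state, so that the interaction is exponentially weak; see \cite{FM,BST,Wr,ZM}. We are not aware of an earlier nonlinear stability theorem for several defects that communicate through wave trains, or for patterns containing large fans of wave trains.

The main difficulty is that no single reference solution stays close to $u$. The phase deviation is unbounded and the defects drift. We therefore linearize only on space-time boxes whose size is logarithmic in the desired accuracy, and we connect distant boxes by a maximum principle. The way we use barriers comes from the theory of monotone schemes \cite{BS}. The Harnack inequality behind it is in the spirit of Hamilton's gradient estimate \cite{Ham} and of Savin's small perturbation theory \cite{Sav}. The exponential weights at the defects are those of \cite{SS}.

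Section \ref{s2} contains the assumptions and results. In Section \ref{s3} we show that the local wavenumber is, up to quadratic errors, an average of its earlier values with \emph{positive} weights. Section \ref{s4} turns this into a maximum principle that is uniform in time. Section \ref{s5} shows that a defect forgets everything except its position, its phase and the incoming perturbation. In Section \ref{s6} we combine these estimates, following the direction of transport through the pattern. The appendices contain a kernel estimate and the application to \eqref{CGL}.

\section{Assumptions and main results}\label{s2}

\begin{assumption}\label{A1}
$D,E\in\R^{n,n}$, the matrix $D+D^\top$ is positive definite, and $f\in C^\infty(\R^n,\R^n)$.
\end{assumption}

A \emph{background} is a rest state $u_\circ$, or a wave train $p(kx-\omega t)$ with $k>0$ and with $p$ of minimal period $2\pi$. For a wave train let $X=2\pi/k$, $y=x-\omega t/k$ and
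\[
\cL=D\partial_y^2+(E+\omega/k)\partial_y+f'(p(ky)).
\]
The Bloch operators $\cL(\nu)=e^{-\nu y}\cL e^{\nu y}$ act on $X$-periodic functions.

\begin{assumption}\label{A2}
All backgrounds are stable in the following sense. For a rest state, the eigenvalues of $-\kappa^2D+i\kappa E+f'(u_\circ)$ have negative real part for all $\kappa\in\R$. For a wave train, the spectrum of $\cL(i\kappa)$, $|\kappa|\le k/2$, lies in the open left half-plane, except for an algebraically simple eigenvalue $0$ at $\kappa=0$. The continuation $\lambda(\nu)$ of this eigenvalue satisfies $\lambda''(0)>0$.
\end{assumption}

A stable wave train lies on a smooth branch $p(\cdot\,;k)$, $\omega(k)$ of stable wave trains,  which defines the group velocity $c_g=\omega'$.

A \emph{defect} with speed $c$ is a bounded solution $u_*(x-ct,t)$ which is not a background, such that $u_*(y,t)$ is $T_*$-periodic (possibly constant) in $t$ and
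\begin{equation}\label{tails}
|u_*(y,t)-u_\pm(y,t)|\le Ce^{-\eta_*|y|},\qquad \pm y\ge0,
\end{equation}
for some $\eta_*>0$. Here $u_\pm$ is a rest state or a wave train $p_\pm(k_\pm y-\omega_\pm t)$, written in the moving frame. A side that carries a wave train is \emph{outgoing} if $\pm(c_g(k_\pm)-c)>0$ and \emph{incoming} if $\pm(c_g(k_\pm)-c)<0$. Let $L^2_\eta$ have the norm $\|wv\|_{L^2}$, where $w(y)=e^{\eta|y|}$ on incoming sides and $w(y)=e^{-\eta|y|}$ on the other sides.

\begin{assumption}\label{A3}
Every defect has the following properties.
\begin{enumerate}
\item[(i)] Each side with a wave train is incoming or outgoing. If both sides are incoming, then $k_+\omega_-\ne k_-\omega_+$.
\item[(ii)] For all sufficiently small $\eta>0$, the period map of the linearization at $u_*$ has its spectrum in $L^2_\eta$ contained in a disc $|z|\le r_\eta<1$, except possibly for the multiplier $1$. The spectral subspace of this multiplier is $L^2_\eta\cap\mathrm{span}\{\partial_yu_*,\partial_tu_*\}|_{t=0}$.
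\end{enumerate}
\end{assumption}

These are the usual conditions of spectral stability; compare \cite{SS,BNSZ2}. Backgrounds, defects and their translates are called \emph{building blocks}.

A \emph{fan} is given by a branch of stable wave trains with wavenumbers between $k^-$ and $k^+$, on which $\omega''\neq0$, and with $c_g(k^-)<c_g(k^+)$. We do not assume that $k^+-k^-$ is small. Let $\cK$ be the inverse of $c_g$ on $[c_g(k^-),c_g(k^+)]$, extended continuously by constants. The fan with centre $x_f$ and age $t_f>0$ is the rarefaction wave
\begin{equation}\label{fan}
\bar k(x,t)=\cK\Big(\frac{x-x_f}{t+t_f}\Big).
\end{equation}
At time $t$ it occupies the interval on which $\bar k_x\ne0$.

\begin{assumption}\label{A4}
The \emph{pattern} consists of defects $u_1,\dots,u_N$ with speeds $c_1,\dots,c_N$, which divide the line into $N+1$ \emph{cells}. Each cell carries a rest state, a wave train with constant wavenumber $\bar k$, or a fan. The backgrounds of each defect are, up to phase, the states at the adjacent ends of the neighbouring cells. A cell with a fan is outgoing for the defects that bound it.
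\end{assumption}

We call the pattern \emph{diverging} if $c_1<\dots<c_N$. Fix $L_0$ larger than all spatial periods that occur. For a given branch of wave trains let
\[
d_k(x,t)=\min_{\phi\in\R}\|u(x+\cdot,t)-p(\phi+k\,\cdot\,;k)\|_{L^\infty(-L_0,L_0)} .
\]
In a cell with wave trains we set $d(x,t)=d_{\bar k(x,t)}(x,t)$. In a cell with a rest state we set $d(x,t)=\|u(x+\cdot,t)-u_\circ\|_{L^\infty(-L_0,L_0)}$.

\begin{definition}
We say that $u(\cdot,t)$ is \emph{$(\delta,r)$-close} to the pattern with cores $\xi_1<\dots<\xi_N$ if
\begin{enumerate}
\item[(i)] for each $j$ there is $\vartheta_j$ with $|u(x,t)-u_j(x-\xi_j,\vartheta_j)|\le\delta$ for $|x-\xi_j|\le r$;
\item[(ii)] $d(x,t)\le\delta$ whenever $x$ has distance at least $r/2$ from all cores.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
Let Assumptions \ref{A1}--\ref{A4} hold. There is $L>0$, and for each $\theta\in(0,1)$ there is $\eps_0>0$, with the following property. Let $0<\eps\le\eps_0$ and $\ell=|\log\eps|$. Suppose that $u(\cdot,0)\in L^\infty$ is $(\eps,L\ell)$-close to the pattern, that the fans lie in their cells and have age $t_f\ge\eps^{-20}$, and that the cores have distance greater than $\ell^2$ from each other and from the fans.

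Then there are $t_c\in(0,\infty]$ and Lipschitz curves $\xi_j$, starting at the cores and satisfying $|\dot\xi_j-c_j|\le\eps^\theta$, such that for $0\le t<t_c$ the solution of \eqref{RD} exists and is $(\eps^\theta,L\ell)$-close to the pattern with cores $\xi_j(t)$. Either $t_c=\infty$, or two cores have distance $\ell^2$ at time $t_c$. For a diverging pattern $t_c=\infty$.
\end{theorem}

The initial data may contain arbitrary bounded perturbations of size $O(\eps)$ and arbitrary phase modulations with derivative $O(\eps/\ell)$. The modulation itself may be unbounded. A constant offset of an incoming wavenumber is allowed, so the solution need not converge to the defects $u_j$. It does converge if the incoming perturbation decays. Let $\cE(r)$ be the supremum of $d(x,0)$ over those $|x|\ge r$ which lie in an unbounded cell that is incoming for its defect. If there is no such cell, set $\cE=0$.

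\begin{theorem}\label{conv}
In Theorem \ref{main} let the pattern be diverging, and let $\cE(r)\to0$ as $r\to\infty$. There is $K>0$, depending only on the pattern, such that the following holds with
\[
\zeta(t)=\cE(t/K)+e^{-t/K}.
\]
For every $j$ and all large $t$ there are $\hat\xi_j(t)$ and $\vartheta_j(t)$ with $|\hat\xi_j(t)-\xi_j(t)|\le1$ and
\begin{equation}\label{rate}
|u(x,t)-u_j(x-\hat\xi_j(t),\vartheta_j(t))|\le\zeta(t)^\theta\qquad\text{for }|x-\hat\xi_j(t)|\le|\log\zeta(t)|.
\end{equation}
If $\zeta^\theta$ is integrable at infinity, then $\vartheta_j$ can be chosen so that $\hat\xi_j(t)-c_jt$ and $\vartheta_j(t)-t$ converge, with error $O(\int_{t-1}^\infty\zeta^\theta)$.
\end{theorem}

In particular, if no characteristic enters from infinity, then all defects are approached exponentially fast, without any localization of the data.

\begin{remark}\label{gauge}
The restriction $k>0$ loses nothing for \eqref{CGL}. The function $u=e^{i(k_0x-\omega_0t)}U$ solves a system of the form \eqref{RD} in which all wavenumbers are shifted by $k_0$. For generic $\omega_0$, a modulated wave $e^{-i\omega t}V(x-ct)$ becomes a defect whose space and time derivatives span the translation and gauge modes. The fronts of \cite{BD} are of this kind, with a rest state on one side and an incoming wave train on the other.
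\end{remark}

For the application, take real coefficients $\alpha,\beta_2>0>\beta_0,\beta_4$ with $3\beta_2^2>16\beta_0\beta_4$. Let $r_1<r_2$ be the positive zeros of $G(r^2)$, and let $V$ be the decreasing travelling front of \eqref{CGL} from $r_2$ to $0$. Its speed $c$ is positive.

\begin{corollary}\label{cor}
Let $U^\circ:\R\to[0,r_2]$ be continuous with compact support, and let $U^\circ\ge(r_1+r_2)/2$ on a sufficiently long interval. For each $\delta>0$ there is $\delta'>0$ such that the following holds for all complex coefficients within $\delta'$ of the given ones and all complex data with $\|U(\cdot,0)-U^\circ\|_{L^\infty}\le\delta'$. The solution of \eqref{CGL} is global, and there are curves $\xi_\pm$ with $|\dot\xi_\pm\mp c|\le\delta$ such that for all large $t$
\[
\sup_{x\in\R}\Big|\,|U(x,t)|-\min\{V(x-\xi_+(t)),V(\xi_-(t)-x)\}\Big|\le\delta .
\]
\end{corollary}

\begin{remark}
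We do not treat contact defects, for which $c_g=c$, or the outcome of collisions. We do not reach $\theta=1$. The convergence in Theorem \ref{conv} holds on growing neighbourhoods of the cores, and we make no claim of uniform decay inside the cells.
\end{remark}

\section{Linear estimates and a mean value formula}\label{s3}

Throughout, $\ell$ is a large parameter. We write
\[
a\preceq b\qquad\text{if}\qquad a\le e^{o(\ell)}b\quad\text{as }\ell\to\infty .
\]
The function $o(\ell)$ and the threshold for $\ell$ may depend on the pattern, on constants already fixed, and on the functions $o(\ell)$ in the hypotheses of a statement. They never depend on the solution, the position or the time. The same applies to the constants $c,C>0$ in estimates. For $P=(x,t)$ we set
\[
\cQ_r(P)=[x-r,x+r]\times[t-r,t],\qquad P+z=(x+z,t).
\]
We cut off $f$ outside a large ball containing the values of all building blocks, so that $f$ has bounded derivatives. The solutions in Theorem \ref{main} will stay in this ball. In Sections \ref{s3}--\ref{s5}, $u$ is a solution with values in this ball at all times under consideration.

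\subsection{Linearization on logarithmic boxes}

If $v_t=Dv_{xx}+Ev_x+a(x,t)v$ with bounded $a$, then Gaussian bounds and Gronwall's inequality give
\begin{equation}\label{speed}
|v(x,t)|\le Ce^{C(t-s)}\sup_y e^{-|x-y|}|v(y,s)|,\qquad t\ge s.
\end{equation}

\begin{lemma}\label{lin}
Let $\bar u$ be a building block and $\Phi(t,s)$ the evolution of the linearization at $\bar u$. Then $\|\Phi(t,s)\|_{L^\infty\to L^\infty}\le C_\gamma e^{\gamma(t-s)}$ for every $\gamma>0$.

Moreover, for each $K$ there is $K'$ with the following property. Suppose that $|u-\bar u|\le\delta\le e^{-\ell/2}$ on an interval $I$ at time $s$, and let $v_0=1_I(u-\bar u)(\cdot,s)$. Then
\begin{equation}\label{linerr}
|u-\bar u-\Phi(t,s)v_0|\preceq\delta^2+e^{-2\ell},\qquad |u-\bar u|\preceq\delta+e^{-2\ell}
\end{equation}
for $0\le t-s\le K\ell$, at all points of $I$ with distance at least $K'\ell$ from its ends.
\end{lemma}

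\begin{proof}
To estimate $\Phi(t,s)v$ at $x$ for $|v|\le1$ and $t-s\ge1$, split $v$ at distance $C'(t-s)$ from $x$. By \eqref{speed} the outer part contributes $O(1)$ if $C'$ is large. The inner part has $L^2$-norm $O(\sqrt{t-s})$. For a background, $\Phi$ is bounded in $L^2$; see \eqref{bloch} below for wave trains. For a defect it is bounded in $L^2_\eta$. The weight changes by a factor of at most $e^{C\eta(t-s)}$ over the points involved, and $\eta$ is arbitrarily small. Smoothing from $L^2$ to $L^\infty$ gives the first claim.

Let $u^1$ solve \eqref{RD} with data $\bar u+v_0$ at time $s$. The first claim, Duhamel's formula and a continuity argument give $|u^1-\bar u|\preceq\delta$ and $|u^1-\bar u-\Phi v_0|\preceq\delta^2$ for $t-s\le K\ell$. By \eqref{speed} we have $|u-u^1|\le Ce^{(CK-K')\ell}$ at the stated points.
\end{proof}

\begin{lemma}\label{rest}
There is $\delta_0>0$ such that $|u-u_\circ|\le\delta_0$ on $\cQ_r(P)$ implies $d(P)\le Ce^{-cr}$.
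\end{lemma}

\begin{proof}
For small $\eta$, the linearized semigroup is exponentially stable in the norm $\|v\|=\sup_ye^{-\eta|y-x|}|v(y)|$. The nonlinear remainder for $v=u-u_\circ$ has norm at most $C\delta_0\|v\|+Ce^{-\eta r}$. Apply Gronwall's inequality on $[t-r,t]$.
\end{proof}

\subsection{The local wavenumber}

Fix a cell with wave trains. Let $J$ be a compact interval of stable wavenumbers whose interior contains the range of $\bar k$. We choose it so that $2\pi/k<L_0$ on $J$ and, in the case of a fan, $\omega''\ne0$ on $J$. All estimates below are uniform in $k\in J$ and in the phase.

The map $(\phi,k)\mapsto p(\phi+k\,\cdot\,;k)\in L^2(-L_0,L_0)$ is an embedding for $\phi\in\R/2\pi\mathbb Z$ and $k$ near $J$. Indeed, the difference $g$ of two functions with periods $X_1,X_2$ satisfies
\[
g(y+X_1+X_2)-g(y+X_1)-g(y+X_2)+g(y)=0 .
\]
So $g\equiv0$ if $g$ vanishes on $(-L_0,L_0)$, which proves injectivity. If $(a+by)p'+b\,\partial_kp$ vanishes on this interval, then subtracting its shift by $X$ gives $b=0$, and hence $a=0$.

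The nearest point projection onto this surface defines a smooth functional $Q$ near it with $Q(p(\phi+k\,\cdot\,;k))=k$. The \emph{local wavenumber} of $u$ is
\[
q(x,t)=Q(u(x+\cdot,t)).
\]
It is defined wherever some $d_k$ is small, and
\begin{equation}\label{qd}
|q-k|\le Cd_k,\qquad d_{k'}\le d_k+C|k-k'|.
\end{equation}

We shall often use the following observation, which we call \emph{gluing}. Suppose that $d_k(\cdot,t)\le\delta$ at points with spacing at most $X$ throughout an interval of length $r\ge1$. Successive windows overlap in a full period, so their optimal phases match up to $C\delta$. Hence $u(\cdot,t)$ is within $Cr\delta$ of a single wave train on the whole interval. In the same way, closeness to a defect extends into an adjacent interval on which $d$ and the tail \eqref{tails} are small.

\subsection{Averaging with positive weights}

Normalize the eigenfunction $w(y,\nu)$ of $\cL(\nu)$ for $\lambda(\nu)$ analytically, with $w(\cdot,0)=p'$. Differentiating the family of wave trains in $k$, and $e^{\nu y+\lambda(\nu)t}w$ in $\nu$, gives two solutions of $v_t=\cL v$:
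\[
\big(y+(\omega/k-c_g)t\big)p'+\partial_kp,\qquad \big(y+\lambda'(0)t\big)p'+\partial_\nu w(\cdot,0).
\]
Their difference is periodic in $y$. Since $0$ is a simple eigenvalue of $\cL(0)$, it follows that
\begin{equation}\label{jet}
\lambda'(0)=\omega/k-c_g(k),\qquad \partial_\nu w(\cdot,0)-\partial_kp\in\mathrm{span}\{p'\}.
\end{equation}
Fix a small $\kappa_0>0$. The Bloch transform and Assumption \ref{A2} give the standard decomposition (see \cite{Schn,DSSS})
\begin{equation}\label{bloch}
e^{t\cL}v_0=v^c+v^s,\qquad v^c(y,t)=\int_{-\kappa_0}^{\kappa_0}a(\kappa)e^{i\kappa y+t\lambda(i\kappa)}w(y,i\kappa)\,d\kappa,
\end{equation}
where $\|a\|_{L^2}\le C\|v_0\|_{L^2}$ and $\|v^s(t)\|_{H^1}\le Ce^{-ct}\|v_0\|_{L^2}$ for $t\ge1$.

Let $\chi\in C_c^\infty(-2\kappa_0,2\kappa_0)$ be real, even, and equal to $1$ on $[-\kappa_0,\kappa_0]$. For $T>0$, $j\in\mathbb Z$ and $b$ analytic in $|\nu|<3\kappa_0$ with $|b|\le C$, define
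\[
G^b_j=\frac X{2\pi}\int\chi(\kappa)b(i\kappa)e^{T\lambda(i\kappa)-i\kappa jX}\,d\kappa,\qquad s_j=jX-\lambda'(0)T .
\]
By Fourier inversion,
\begin{equation}\label{fourier}
\sum_jG_j^be^{i\kappa jX}=b(i\kappa)e^{T\lambda(i\kappa)},\qquad|\kappa|\le\kappa_0 .
\end{equation}

\begin{lemma}\label{kernel}
For each sufficiently small $\sigma>0$ the following statements hold for large $T$.
\begin{enumerate}
\item[(i)] $|G_j^b|\le C$ and $\sum_{|s_j|>\sigma T}(1+|s_j|)|G_j^b|\le e^{-cT}$.
\item[(ii)] There is a probability vector $(g_j)$, supported in $|s_j|\le\sigma T$, such that
\[
\sum_j|g_j-G^1_j|+\Big|\sum_jg_js_j\Big|\le e^{-cT},\qquad g_j\ge cT^{-1/2}\ \text{ if }|s_j|\le X .
\]
\item[(iii)] For each $\gamma>0$ there are $\gamma'\in(0,\sigma/4)$ and $c'>0$ such that, for large $T$,
\[
g_{j\pm1}\le(1+\gamma)g_j\ \text{ if }|s_j|\le3\gamma'T,\qquad\sum_{|s_j|\ge\gamma'T}g_j\le e^{-c'T}.
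\]
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{appA}. We fix such a $\sigma<1$. We also require $10\sigma$ to be smaller than every nonzero difference among the speeds $c_j$ and the group velocities at the sides of the defects. For $P=(x,t)$ define the sample points
\[
P_j=(x-c_g(k)T+s_j,\ t-T).
\]
They have spacing $X$, and by \eqref{jet} a wave train with wavenumber $k$ has the same phase at $P$ and at every $P_j$.

\begin{proposition}[Mean value formula]\label{mean}
There are $K_0,K_1$ such that the following holds for large $\ell$, $T=K_0\ell$ and $k\in J$. If $d_k\le e^{-3\ell/4}$ on $\cQ_{K_1\ell}(P)$, then
\begin{align}
\Big|q(P)-\sum_jg_jq(P_j)\Big|&\le e^{-7\ell/5},\label{mv1}\\
d_k(P)&\le C\ell\max_{|s_j|\le\sigma T}|q(P_j)-k|+e^{-7\ell/5}.\label{mv2}
\end{align}
\end{proposition}

\begin{proof}
Choose $K_0$ so that the factors $e^{-cT}$ in \eqref{bloch} and in Lemma \ref{kernel}(i),(ii) are at most $e^{-2\ell}$. Shift time so that $t=2T$. By gluing, $u(\cdot,0)$ is within $C\ell e^{-3\ell/4}$ of a wave train $\bar u$ on the interval of radius $K_1\ell$ about $x$. Use the frame of $\bar u$, with $y=0$ at $P$. Then $P_j$ is the point $y=jX$ at time $T$.

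If $K_1$ is large, Lemma \ref{lin} and \eqref{bloch} give
\[
|u-\bar u-v^c|\preceq e^{-3\ell/2}
\]
on the windows at $P$ and at the points $P_j$ with $|s_j|\le\sigma T$. Here $\|a\|_{L^2}\preceq e^{-3\ell/4}$. The function $\bar u$ is the same on all these windows. Let $Q'$ be the derivative of $Q$ at this function, and set
\[
h_j(s)=Q'[v^c(jX+\cdot,s)]=\int_{-\kappa_0}^{\kappa_0}a(\kappa)m(i\kappa)e^{i\kappa jX+s\lambda(i\kappa)}d\kappa,\qquad m(\nu)=Q'[e^{\nu\,\cdot}w(\cdot,\nu)] .
\]
By Taylor's formula, $q(P_j)-k=h_j(T)$ and $q(P)-k=h_0(2T)$, up to errors $\preceq e^{-3\ell/2}$. Also $|h_j|\le1$ for all $j$. From \eqref{fourier} we get $h_0(2T)=\sum_jG_j^1h_j(T)$. Lemma \ref{kernel}(ii) now gives \eqref{mv1}.

Differentiating $Q(p(\phi+k\,\cdot\,;k))=k$ and using \eqref{jet} shows that $m(0)=0$ and $m'(0)=1$. For small $\kappa_0$ and $|y|\le L_0$, the function
\[
b_y(\nu)=\frac{e^{\nu y}w(y,\nu)-w(y,0)}{m(\nu)}
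\]
is therefore analytic and bounded in $|\nu|<3\kappa_0$. By \eqref{fourier},
\[
v^c(y,2T)=a_0\,p'+\sum_jG_j^{b_y}h_j(T),\qquad a_0=\int_{-\kappa_0}^{\kappa_0}a(\kappa)e^{2T\lambda(i\kappa)}d\kappa .
\]
Take real parts and absorb $a_0p'$ into the phase of $\bar u$, at the cost $O(|a_0|^2)$. Lemma \ref{kernel}(i) gives \eqref{mv2}.
\end{proof}

\section{A maximum principle for the wavenumber}\label{s4}

The errors in \eqref{mv1} cannot be summed over long times. We show that they are much smaller near an extremum of $q$. Say that $u$ is \emph{modulated} on a set if $d\le\delta_0$ there and $\bar k$ has Lipschitz constant at most $\delta_0$. The constant $\delta_0$ does not depend on $\ell$, and this is the point of the next lemma.

\begin{lemma}[Harnack inequality]\label{harnack}
There are $K_2,\ell_0,\delta_0>0$ with the following property. Let $\ell\ge\ell_0$, $M\in J$, and let $h=M-q$ or $h=q-M$. Suppose that $u$ is modulated and $h\ge0$ on $\cQ_{K_2\ell}(P)$. Then
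\begin{equation}
h(P)\le e^{-\ell}\quad\Longrightarrow\quad d_M\le e^{-3\ell/4}\ \text{ on }\cQ_{2K_1\ell}(P).\tag{$H_\ell$}
\end{equation}
In that case \eqref{mv1} and \eqref{mv2} hold with $k=M$ at $P$ and at $P\pm X$, where $X=2\pi/M$.
\end{lemma}

\begin{proof}
Call $P$ \emph{$\ell$-admissible} if $u$ is modulated and $h\ge0$ on $\cQ_{K_2\ell}(P)$. For such points we prove $(H_\ell)$ together with the gradient bound
\begin{equation}
h(P\pm X)\le a_\ell\,h(P)+e^{-\ell},\qquad a_\ell=1+2\gamma-\ell^{-1/2}.\tag{$S_\ell$}
\end{equation}
The constants will be chosen in the order $m,K',\gamma,\beta,K_2,\ell_0,\delta_0$. We take $\ell_0\ge\gamma^{-2}$, so that $a_\ell\ge1+\gamma$.

\smallskip\noindent\textbf{Step 1: Setting up the induction.}
Let $\ell_0\le\ell\le2\ell_0$. By \eqref{qd} we have $|h(P\pm X)-h(P)|\le C\delta_0$, and $d_M\le C\ell_0\delta_0+Ch(P)$ on $\cQ_{2K_1\ell}(P)$. Both claims follow if $\ell_0$ is large and $\delta_0$ is small.

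Now let $\ell>2\ell_0$, and set
\[
\ell_1=0.8\,\ell,\qquad\ell_2=(1-\beta)\ell,\qquad T=K_0\ell_1,
\]
where $0<\beta\le0.05$. It suffices to deduce $(H_\ell)$ and $(S_\ell)$ from $(H_{\ell_1})$ and $(S_{\ell_2})$. All points used below lie in a box $\cQ_{C\ell}(P)$ with $C$ independent of $K_2$. If $\beta K_2\ge C$, they are $\ell_1$- and $\ell_2$-admissible. Hence, at any such point where $h\le e^{-\ell_1}$, the formulas \eqref{mv1} and \eqref{mv2} hold with error $e^{-1.12\ell}$. Since $\sum g_j=1$, we may replace $q$ by $h$ in \eqref{mv1}.

\smallskip\noindent\textbf{Step 2: Proof of $(H_\ell)$.}
Let $h(P)\le e^{-\ell}$. Fix an integer $m$, independent of $\ell$, with $mT\ge2K_1\ell$. Choose $j_0$ with $|s_{j_0}|\le X$, and put $P^0=P$, $P^{i+1}=(P^i)_{j_0}$. As long as $h(P^i)\le e^{-\ell_1}$, positivity of $h$ and Lemma \ref{kernel}(ii) give
\[
h(P^{i+1})\le C\sqrt\ell\,\big(h(P^i)+e^{-1.12\ell}\big).
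\]
Thus $h(P^i)\le e^{-0.95\ell}$ for $i\le m+1$. Iterating $(S_{\ell_2})$ yields
\[
h(P^i+jX)\le(1+2\gamma)^{|j|}(1+|j|)e^{-0.95\ell}\le e^{-0.9\ell}\qquad\text{for }|j|X\le2K'\ell,
\]
provided $\gamma$ is small in terms of $K'$.

Apply \eqref{mv2} at the points $P^m+jX$ with $|j|X\le K'\ell$. For large $K'$ their sample points are among the points $P^{m+1}+jX$ just estimated. We obtain $d_M(P^m+jX)\preceq e^{-0.9\ell}$. By gluing and Lemma \ref{lin}, this bound propagates forward over the time $mT$. If $K'$ is large, it covers $\cQ_{2K_1\ell}(P)$. This proves $(H_\ell)$.

\smallskip\noindent\textbf{Step 3: Proof of $(S_\ell)$.}
The two signs are treated alike, so we consider $P+X$. Note that $a_\ell-a_{\ell_2}\ge\frac\beta2\ell^{-1/2}$. If $h(P)\ge e^{-\ell_1}$, then $e^{-\ell_2}\le(a_\ell-a_{\ell_2})h(P)$, and $(S_{\ell_2})$ implies $(S_\ell)$.

Let $h(P)\le e^{-\ell_1}$. Put $h_j=h(P_j)$ and $\psi_j=a_{\ell_2}h_j-h_{j+1}$. By \eqref{mv1} at $P$ and at $P+X$,
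\begin{equation}\label{psi}
a_{\ell_2}h(P)-h(P+X)\ge\sum_jg_j\psi_j-Ce^{-1.12\ell}.
\end{equation}
Take $\gamma',c'$ from Lemma \ref{kernel}(iii). Choose $\chi_j\in[0,1]$ equal to $1$ for $|s_j|\le\gamma'T$ and to $0$ for $|s_j|\ge2\gamma'T$, with $|\chi_j-\chi_{j-1}|\le C/\ell$. In the outer part of the sum we use $\psi_j\ge-e^{-\ell_2}$:
\[
\sum_jg_j(1-\chi_j)\psi_j\ge-e^{-\ell_2-c'T}\ge-e^{-(1+\beta)\ell},
\]
where the last inequality determines $\beta$. In the inner part we sum by parts and use $h_j\ge0$ and $g_{j-1}\le a_{\ell_2}g_j$:
\begin{align*}
\sum_jg_j\chi_j\psi_j&=\sum_j(a_{\ell_2}g_j\chi_j-g_{j-1}\chi_{j-1})h_j\ge a_{\ell_2}\sum_j(\chi_j-\chi_{j-1})g_jh_j\\
&\ge-\frac C\ell\big(h(P)+e^{-1.12\ell}\big).
\end{align*}
Inserting both bounds in \eqref{psi} gives $h(P+X)\le(a_{\ell_2}+C/\ell)h(P)+e^{-\ell}$. Since $a_{\ell_2}+C/\ell\le a_\ell$ for large $\ell$, this is $(S_\ell)$.
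\end{proof}

We next describe domains with moving boundaries. Let $t_*<\infty$, and let $\rho_1=t,\rho_2,\dots$ be at most four functions on $\R\times[0,t_*]$ whose Lipschitz constants are bounded by a fixed number. Consider the lines whose speed is within $2\sigma$ of the range of $c_g(\bar k)$. We call $\rho_i$ an \emph{entrance} if it increases at rate at least $\sigma$ along all these lines, and an \emph{exit} if it decreases at rate at least $\sigma$. Thus $\rho_1$ is an entrance. Put $\Omega=\{\min_i\rho_i\ge0\}$.

\begin{proposition}[Maximum principle]\label{maxp}
Let $\delta_0$ be sufficiently small, $K_3$ sufficiently large, and $R=K_3\ell$. Let $\bar k$ be constant, or a fan of age $t_f\ge e^{20\ell}$. Suppose that each $\rho_i$ is an entrance or an exit, and that $u$ is modulated on $\Omega$.

If $d\preceq e^{-\ell}$ at the points of $\Omega$ where some entrance is at most $R$, then $d\preceq e^{-\ell}$ at the points of $\Omega$ where all exits are at least $3R$. The estimate does not depend on $t_*$.
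\end{proposition}

\begin{proof}
\textbf{Step 1: The barrier.}
Choose $a$ with $e^{-\ell}\le a\preceq e^{-\ell}$ such that $|q-\bar k|\le a$ wherever an entrance is at most $R$. If $\bar k$ is constant, let $b=\bar k$. For a fan let
\[
b=\cK_a(z)+C_1a,\qquad z=\frac{x-x_f}{t+t_f},
\]
where $\cK_a$ is the mollification of $\cK$ at scale $a$. For large $C_1$ we have $\bar k\le b\le\bar k+Ca$, and
\begin{equation}\label{super}
b_t+c_g(M)b_x=\frac{\cK_a'(z)\,(c_g(M)-z)}{t+t_f}\ge0\qquad\text{if }M\in J,\ M\ge b(x,t).
\end{equation}
Indeed, $|c_g(\cK(z))-z|\le a$ on the support of $\cK_a'$, so both factors in the numerator have the sign of $\omega''$ there. Define
\[
B=b+a\Big[1+\sum_{\rm entrances}\big(1-(1+\rho_i)^{-1/20}\big)+\sum_{\rm exits}e^{\eta_0(2R-\rho_i)}\Big].
\]
Here $\eta_0$ is small in terms of $K_2$, and $K_3\ge1/\eta_0$. We claim that $q\le B$ on $\Omega$.

\smallskip\noindent\textbf{Step 2: An almost maximal point.}
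Suppose that $S=\sup_\Omega(q-B)>0$. Set
\[
\mu=a\Big[\sum_{\rm entrances}(1+\rho_i)^{-21/20}+\sum_{\rm exits}e^{\eta_0(2R-\rho_i)}\Big].
\]
This function has a positive lower bound because $\rho_1\le t_*$. So there is $P=(x,t)\in\Omega$ with
\[
(q-B)(P)>\max\{0,\,S-\mu(P)^2\}.
\]
From now on $\mu=\mu(P)$ and $\ell'=|\log\mu|$. Since $B(P)<q(P)\le\bar k(P)+C\delta_0$, we have $\mu\le C\delta_0+4a$, so $\ell'$ is as large as we wish.

All $\rho_i(P)$ exceed $R$. For entrances this follows from the choice of $a$, and for exits from $ae^{\eta_0R}\ge1$. The definition of $\mu$ gives $\ell'\le\ell+2\log(1+\rho_i(P))$ for an entrance and $\ell'\le\ell+\eta_0\rho_i(P)$ for an exit. In both cases $\ell'\le2\eta_0\rho_i(P)$. For small $\eta_0$, each $\rho_i$ therefore changes by at most $\min\{\rho_i(P)/2,\ \ell'/(20\eta_0)\}$ on the box $\cQ=\cQ_{K_2\ell'}(P)$. In particular $\cQ\subset\Omega$.

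On $\cQ$, the entrance terms of $B$ oscillate by at most $C\ell'\mu$, and the exit terms by at most $\mu^{19/20}$. For a fan, $a\ge t_f^{-1/20}$ implies $\mu\ge(t+t_f)^{-11/10}$. Thus on $\cQ$ the space-time derivatives of $b$ satisfy
\begin{equation}\label{bder}
|\nabla b|\le\frac C{t+t_f}\le C\mu^{10/11},\qquad|\nabla^2b|\le\frac C{a(t+t_f)^2}\le\mu^{3/2}.
\end{equation}
Let $M=\sup_\cQ q$. These bounds show that $M-q(P)\le\mathrm{osc}_\cQ B+\mu^2\le\mu^{0.8}$.

\smallskip\noindent\textbf{Step 3: The contradiction.}
Lemma \ref{harnack} applies with $0.8\,\ell'$ in place of $\ell$. With $T=0.8K_0\ell'$ it gives
\[
B(P)+S-\mu^2\le q(P)\le\sum_jg_jq(P_j)+\mu^{1.12}\le\sum_jg_jB(P_j)+S+\mu^{1.12}.
\]
On the other hand, the segments from $P_j$ to $P$ have speeds within $\sigma$ of $c_g(M)$, hence within $2\sigma$ of $c_g(\bar k(P))$. Along them each entrance increases, and each exit decreases, by at least $\sigma T$. Hence $B-b$ increases by at least $c\mu$. Taylor's formula, Lemma \ref{kernel}(ii), \eqref{super} and \eqref{bder} give
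\[
b(P)-\sum_jg_jb(P_j)\ge T\big(b_t+c_g(M)b_x\big)(P)-CT^2\mu^{3/2}\ge-CT^2\mu^{3/2}.
\]
Altogether $c\mu\le\mu^{1.12}+\mu^2+CT^2\mu^{3/2}$, which is false for small $\mu$. This proves $q\le B$. The lower bound follows by reversing the signs of $C_1$ and of the bracket in $B$, and using $h=q-M$.

\smallskip\noindent\textbf{Step 4: From $q$ to $d$.}
We have shown that $|q-\bar k|\le Ca$ wherever all exits are at least $2R$. Let all exits be at least $3R$ at a point $P\in\Omega$. We may assume that all entrances exceed $R$ there. Then $|q-\bar k(P)|\le Ca$ on $\cQ_{K_2\ell}(P)$. Apply Lemma \ref{harnack} with $0.9\,\ell$ in place of $\ell$ and with $M$ the supremum of $q$ on this box. Then \eqref{mv2} and \eqref{qd} give $d(P)\le C\ell a$.
\end{proof}

\section{The dynamics near a defect}\label{s5}

Let $u_*$ be a defect with speed $c$, and let $\mathcal T\subset\R$ be the group of its temporal periods. If $u_*$ is independent of $t$, then $\mathcal T=\R$ and we omit the terms with $\partial_tu_*$ below.

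\begin{lemma}\label{rigid}
There are $L_1,\delta_1,C>0$ such that, with $\|\cdot\|$ the norm of $L^\infty(-L_1,L_1)$,
\begin{align*}
|a|+|b|&\le C\|(a\partial_y+b\partial_t)u_*(\cdot,\vartheta)\|,\\
|\xi|+\mathrm{dist}(\vartheta'-\vartheta,\mathcal T)&\le C\|u_*(\cdot-\xi,\vartheta')-u_*(\cdot,\vartheta)\| .
\end{align*}
The second estimate holds whenever the norm on its right is at most $\delta_1$.
\end{lemma}

\begin{proof}
An identity $u_*(\cdot-\xi,\vartheta')=u_*(\cdot,\vartheta)$ on $\R$ extends to all times by uniqueness and periodicity. If $\xi\ne0$, iterating it and using \eqref{tails} shows that $u_*$ is a background, which is excluded. In the same way, a relation $(a\partial_y+b\partial_t)u_*=0$ at one time holds at all times, and it forces $a=b=0$.

Thus $(\xi,\vartheta)\mapsto u_*(\cdot-\xi,\vartheta)$ is injective on $\R\times\R/\mathcal T$ and has an injective derivative. Its locally uniform limits as $|\xi|\to\infty$ are backgrounds, and these are not in its range. Both estimates follow by contradiction, letting $L_1\to\infty$ and using the compactness of $\R/\mathcal T$.
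\end{proof}

We now fix $K_3$, and with it $R=K_3\ell$. Besides the requirement of Proposition \ref{maxp} we impose two conditions. First, the tails \eqref{tails} are at most $e^{-2\ell}$ for $|y|\ge R/2$. Second, $K_3$ is so large that Lemma \ref{rest} gives, for cores moving with speeds close to $c_j$,
\begin{equation}\label{restcell}
d\le e^{-\ell}\quad\text{in a cell with a rest state, for $t\ge R$ and at distance $\ge4R$ from the cores,}
\end{equation}
provided $d\le\delta_0$ up to that time at distance at least $R$ from the cores.

\begin{proposition}\label{core}
There are $K_4\ge K_3$ and $L\ge20K_3$ such that the following holds with $\tau=K_4\ell$. Let $e^{-\ell}\le\delta\le e^{-2\ell/3}$, and suppose that at some time $t_0$
\begin{enumerate}
\item[(a)] $|u(x,t_0)-u_*(x-\xi,\vartheta)|\le\delta$ for $|x-\xi|\le L\ell$;
\item[(b)] $d(x,t_0)\preceq e^{-\ell}$ for $5R\le|x-\xi|\le L\ell$ on each incoming side.
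\end{enumerate}
Then there are $\xi',\vartheta'$ with $|\xi'-\xi|+|\vartheta'-\vartheta|\preceq\delta$ such that
\[
|u(x,t_0+s)-u_*(x-\xi'-cs,\vartheta'+s)|\preceq e^{-\ell}\qquad\text{for }\tau\le s\le2\tau,\quad|x-\xi'-cs|\le10R .
\]
\end{proposition}

\begin{proof}
By (b) and gluing, on each incoming side $u(\cdot,t_0)$ is within $\preceq e^{-\ell}$ of a single wave train. By (a), the phase of this wave train differs from the asymptotic phase of $u_*(\cdot-\xi,\vartheta)$ by $\preceq\delta$. A change $(\Delta\xi,\Delta\vartheta)$ of the parameters changes the asymptotic phases by $-k_\pm\Delta\xi-\omega_\pm\Delta\vartheta$. By Assumption \ref{A3}(i), a change of size $\preceq\delta$ removes the phase difference on all incoming sides.

After this change, the restriction $v_0$ of $u(\cdot,t_0)-u_*(\cdot-\xi,\vartheta)$ to the interval in (a) splits as
\[
v_0=v_1+v_2,\qquad|v_1|\preceq\delta,\qquad|v_2|\preceq e^{-\ell},
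\]
where $v_1$ vanishes beyond distance $6R$ on incoming sides. Let $y=x-\xi-cs$, and let $\Phi(s)$ be the linearized evolution starting at $t_0$. Lemma \ref{lin} gives $|\Phi(s)v_1|\preceq\delta$ and $|\Phi(s)v_2|\preceq e^{-\ell}$ for $s=O(\ell)$.

Fix one $\eta$ as in Assumption \ref{A3}(ii). Then $\|v_1\|_{L^2_\eta}\le Ce^{6\eta R}$, whatever the value of $L$. The spectral decomposition of the period map and parabolic smoothing provide $\beta>0$ and numbers $a,b$ such that
\[
\big|\Phi(s)v_1-(a\partial_y+b\partial_t)u_*(y,\vartheta+s)\big|\le Ce^{17\eta R-\beta s}\qquad\text{for }|y|\le11R,\ s\ge T_*+1 .
\]
Choose $K_4$ so that the right-hand side is at most $e^{-\ell}$ for $s\ge\tau$. Lemma \ref{rigid} then gives $|a|+|b|\preceq\delta$.

Finally choose $L$ so that \eqref{linerr} holds for $s\le2\tau$ and $|y|\le11R$. Absorb the term $(a\partial_y+b\partial_t)u_*$ by setting $\xi'=\xi-a$ and $\vartheta'=\vartheta+b$. The remaining errors are $\preceq\delta^2+e^{-\ell}\le2e^{-\ell}$.
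\end{proof}

\section{Nonlinear stability}\label{s6}

Draw an arrow from a cell to an adjacent defect if that side is incoming, and from the defect to the cell if it is outgoing. Cells and defects alternate along a line, so there is no directed cycle. We can therefore order them in such a way that every arrow points forward. Proposition \ref{maxp} controls a cell by the defects that precede it, and Proposition \ref{core} controls a defect by the cells that precede it.

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1: Short times.}
Suppose that $u$ is $(\delta,L\ell)$-close at some time $t_0$, where $\eps\le\delta\le\eps^{2/3}$, and that the cores have distance at least $\ell^2$ from each other and from the fans. By gluing, on every interval of length $O(\ell)$ the function $u(\cdot,t_0)$ is within $\preceq\delta$ of a single building block. Here we use that a fan varies by only $O(\ell\eps^{20})$ on boxes of size $O(\ell)$. By Lemma \ref{lin}, for $0\le s\le2\tau$,
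\begin{equation}\label{short}
u(\cdot,t_0+s)\text{ is }(\delta',L\ell)\text{-close with cores }\xi_j+c_js,\qquad\delta'\preceq\delta .
\end{equation}
By \eqref{tails}, this gives $d\preceq\delta$ at distance at least $2R/3$ from the cores. It also shows that $u$ stays in the ball where $f$ was not modified.

\smallskip\noindent\textbf{Step 2: The induction in time.}
Let $t_i=i\tau$ and $\delta=\eps^{(2+\theta)/3}$. Assume that $u(\cdot,t_i)$ is $(\delta,L\ell)$-close with cores $\xi_j^i$ for $i\le m$, and that
\begin{equation}\label{incr}
|\xi_j^{i+1}-\xi_j^i-c_j\tau|\le\eps^{(1+2\theta)/3}\qquad\text{for }i<m .
\end{equation}
This holds for $m=0$. Let $\xi_j(t)$ be the piecewise linear interpolation, continued with slope $c_j$ on $[t_m,t_{m+1}]$. The distance between a fan and an adjacent core increases, by Assumption \ref{A4}. Assume that the distances between cores exceed $\ell^2$ on $[0,t_m]$. By Step 1, $d\le\delta_0$ for $t\le t_{m+1}$ at distance at least $R$ from the cores.

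We claim that the following statements hold for all $t\le t_{m+1}$, uniformly in $m$.
\begin{enumerate}
\item[(C)] In each cell, $d\preceq\eps$ at distance at least $4R$ from the cores.
\item[(D)] For each defect there are $\xi,\vartheta$ with $|\xi-\xi_j(t)|\le1$ such that $|u(x,t)-u_j(x-\xi,\vartheta)|\preceq\eps$ for $|x-\xi|\le10R$.
\end{enumerate}
For $t\le2\tau$ they follow from Step 1, applied to the initial data with $\delta=\eps$. For later times we go through the cells and defects in the order fixed above.

For a cell with a rest state, (C) is \eqref{restcell}. For a cell with wave trains between the defects $j$ and $j+1$ we apply Proposition \ref{maxp} with $t_*=t_{m+1}$ and
\[
\rho_1=t,\qquad\rho_2=x-\xi_j(t)-R,\qquad\rho_3=\xi_{j+1}(t)-x-R,
\]
omitting a function if the cell is unbounded on that side. By the choice of $\sigma$, an outgoing side of a defect gives an entrance and an incoming side gives an exit. The required bound on $d$ holds for $t\le R$ by Step 1. At an outgoing side it follows from \eqref{tails} and from (D) for that defect, which precedes the cell. This proves (C).

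For a defect, choose $i\le m$ with $\tau\le t-t_i\le2\tau$ and apply Proposition \ref{core} at time $t_i$. Its hypothesis (a) is the induction hypothesis. Its hypothesis (b) is (C) for the incoming cells, which precede the defect. Together with \eqref{incr} this proves (D).

Each cell and each defect has been treated once, for all times simultaneously. The factors $e^{o(\ell)}$ in (C) and (D) therefore do not depend on $m$.

\smallskip\noindent\textbf{Step 3: Conclusion.}
At $t=t_{m+1}$ apply Proposition \ref{core} with $t_0=t_m$, and put $\xi_j^{m+1}=\xi'+c_j\tau$. Then $|\xi_j^{m+1}-\xi_j^m-c_j\tau|\preceq\delta$, which gives \eqref{incr} for $i=m$. Gluing this estimate to (C) shows that $u(\cdot,t_{m+1})$ is $(\delta'',L\ell)$-close with $\delta''\preceq\eps$. For small $\eps$ we have $\delta''\le\delta$, and the induction continues.

We stop only when two cores have come within distance $\ell^2$. By \eqref{short} and \eqref{incr}, the solution is $(\eps^\theta,L\ell)$-close with cores $\xi_j(t)$ at all intermediate times, and $|\dot\xi_j-c_j|\le\eps^\theta$. In a diverging pattern the distances between cores increase, so $t_c=\infty$.
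\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
We may assume $\theta\ge2/3$. Now $\eps$ is fixed, and $\ell\ge\frac45|\log\eps|$ is a free parameter. By Theorem \ref{main}, $d\le\delta_0$ for all times at distance at least $R=K_3\ell$ from the cores. Let
\[
\Theta(\ell)=\inf\{r\ge0:\cE(r)\le e^{-\ell}\}+\ell+\max_j|\xi_j(0)| .
\]
We say that a statement holds \emph{eventually} if it holds for all such $\ell$ and all $t\ge C\Theta(\ell)$, with $C$ depending only on the pattern. We prove the following two statements, in the same order as before.
\begin{enumerate}
\item[(C$'$)] On an incoming side, eventually $d\preceq e^{-\ell}$ at distances between $4R$ and $3L\ell$ from the core.
\item[(D$'$)] Eventually there are $\xi,\vartheta$ with $|\xi-\xi_j(t)|\le1$ such that $|u(x,t)-u_j(x-\xi,\vartheta)|\preceq e^{-\ell}$ for $|x-\xi|\le2L\ell$.
\end{enumerate}

\noindent\textbf{Step 1: Proof of (C$'$).}
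By symmetry we consider the left side of the defect $j$, so that $c_g>c_j$. Put $c'=(c_g+c_j)/2$. We apply Proposition \ref{maxp} with the two exits
\[
\xi_j(t)-x-R,\qquad x'+c'(t-t')-x .
\]
If the cell is unbounded, take $t'=0$ and $x'=-C\Theta(\ell)$. The only entrance is $t$. For large $C$, the bound on $d$ for $t\le R$ follows from the definition of $\Theta$, gluing and Lemma \ref{lin}.

If the cell is bounded, then $c_g>c_{j-1}$, so it is outgoing for the defect $j-1$. Let (D$'$) hold for that defect from time $t'=C\Theta(\ell)>R$ on. Take $x'=\xi_{j-1}(t')$ and add the entrance $x-\xi_{j-1}(t)-R$. Then $\Omega\subset\{t\ge t'\}$, and (D$'$) gives the bound at the entrance.

In both cases the second exit exceeds the first for $t\ge C'\Theta(\ell)$, because $c'\ge c_j+5\sigma$. By then the cell is also wider than $4L\ell$, since the pattern diverges. This proves (C$'$).

\smallskip\noindent\textbf{Step 2: Proof of (D$'$).}
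Let $t(\ell)$ be a time from which on hypothesis (a) of Proposition \ref{core} holds with $\delta=e^{-2\ell/3}$ and some $\xi$ with $|\xi-\xi_j(t)|\le1$. By Theorem \ref{main} we may take $t(\ell)=0$ if $\ell\le|\log\eps|$. Hypothesis (b) holds eventually by (C$'$). Hence for
\[
t\ge t':=\max\{t(\ell),C\Theta(\ell)\}+\tau
\]
the estimate in (D$'$) holds on $|x-\xi|\le10R$. Lemma \ref{rigid} and Theorem \ref{main} show that $|\xi-\xi_j(t)|\le1$.

To extend the estimate by gluing, we need $d\preceq e^{-\ell}$ at distances between $4R$ and $3L\ell$ on both sides. On an incoming side this is (C$'$). For a rest state it is \eqref{restcell}. On an outgoing side, say the right one, let $c'$ be the midpoint of $c_j$ and $\min\{c_g,c_{j+1}\}$, where $c_{N+1}=\infty$. Apply Proposition \ref{maxp} with the entrance $x-\xi_j(t)-R$ and the exit $\xi_j(t')+c'(t-t')-x$. The resulting wedge lies in $\{t\ge t'\}$ and stays away from the next core and from any fan, so $\bar k$ is constant on it. We obtain the required bound for $t\ge t'+C\ell$.

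Thus the full estimate in (D$'$) holds for $t\ge t'+C\ell$. It implies hypothesis (a) with $\frac54\ell$ in place of $\ell$. We may therefore take
\[
t(\tfrac54\ell)\le\max\{t(\ell),C\Theta(\ell)\}+C\ell .
\]
Since $\Theta$ is nondecreasing and $\Theta(\ell)\ge\ell$, summing a geometric series gives $t(\ell)\le C'\Theta(\ell)$. No factors $e^{o(\ell)}$ accumulate in this iteration, because (a) contains none. This proves (D$'$).

\smallskip\noindent\textbf{Step 3: Rates.}
For large $t$ put $\ell=|\log\zeta(t)|$. Then $\ell\le t/K$ and $\cE(t/K)\le e^{-\ell}$, so $\Theta(\ell)\le3t/K$. If $K$ is large, (D$'$) gives \eqref{rate}.

Propagate \eqref{rate} over a time $s\in[0,1]$ by \eqref{speed}, and compare the result with \eqref{rate} at time $t+s$. Lemma \ref{rigid} yields
\[
|\hat\xi_j(t+s)-\hat\xi_j(t)-c_js|+\mathrm{dist}\big(\vartheta_j(t+s)-\vartheta_j(t)-s,\mathcal T\big)\le C\zeta(t)^\theta .
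\]
Choose the representatives $\vartheta_j$ accordingly and sum over unit time steps. Since $\zeta$ is nonincreasing, the last assertion follows.
\end{proof}

\appendix

\section{Proof of Lemma \ref{kernel}}\label{appA}

Put $\tilde\lambda(\nu)=\lambda(\nu)-\lambda'(0)\nu$. The exponent in $G_j^b$ is then $T\tilde\lambda(\nu)-\nu s_j$ with $\nu=i\kappa$. The function $\tilde\lambda$ is real on the real axis and $\tilde\lambda''(0)>0$. Hence, for small $\kappa_0$,
\[
\Re\tilde\lambda(\eta+i\kappa)\le\tilde\lambda(\eta)-c\kappa^2,\qquad0\le\tilde\lambda(\eta)\le C\eta^2\qquad\text{for }|\eta|,|\kappa|\le2\kappa_0 .
\]
Move the segment $|\kappa|\le\kappa_0$ to the line $\Re\nu=\eta$, where $\eta s_j\ge0$ and $|\eta|\ll\kappa_0$. The two horizontal segments and the part $|\kappa|\ge\kappa_0$ contribute $O(e^{-c_*T})$, with $c_*>0$ independent of $\eta$ and $\sigma$. Thus
\begin{equation}\label{shift}
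G_j^b=\frac X{2\pi}\int_{-\kappa_0}^{\kappa_0}b(\eta+i\kappa)e^{T\tilde\lambda(\eta+i\kappa)-(\eta+i\kappa)s_j}\,d\kappa+O(e^{-c_*T}).
\end{equation}
Taking $\eta=0$ gives $|G_j^b|\le C$. For $|s_j|>\sigma T$, taking $|\eta|=\sigma/2C$ gives $|G_j^b|\le Ce^{-cT}$. Four integrations by parts in the definition of $G_j^b$ give $|G_j^b|\le CT^4|s_j|^{-4}$. Hence $|G_j^b|\le Ce^{-cT/4}T^3|s_j|^{-3}$ for $|s_j|>\sigma T$, and (i) follows.

For $|s_j|\le\sigma T$ let $z=s_j/T$, and choose the real saddle point $\eta$ with $\tilde\lambda'(\eta)=z$. The function $I(z)=\eta z-\tilde\lambda(\eta)$ satisfies $cz^2\le I(z)\le Cz^2$ and $|I'(z)|\le C|z|$. Choose $\sigma$ so small that $C\sigma^2<c_*/2$. Laplace's method in \eqref{shift} gives, uniformly for $|z|\le\sigma$,
\begin{equation}\label{laplace}
G_j^1=\frac{X}{\sqrt{2\pi T\lambda''(\eta)}}\,e^{-TI(z)}\,(1+o(1))\qquad\text{as }T\to\infty .
\end{equation}
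The numbers $G^1_j$ are real, since $\chi$ is even and $\lambda(\bar\nu)=\overline{\lambda(\nu)}$. So they are positive in this range.

By \eqref{fourier} we have $\sum_jG_j^1e^{i\kappa s_j}=e^{T\tilde\lambda(i\kappa)}$ near $\kappa=0$. Hence $\sum_jG_j^1=1$ and $\sum_jG_j^1s_j=0$. Let $(g_j)$ be the restriction of $(G_j^1)$ to $|s_j|\le\sigma T$, divided by its sum. Then (ii) follows from (i) and \eqref{laplace}. Finally, \eqref{laplace} gives $g_{j\pm1}/g_j\le e^{C\gamma'}(1+o(1))$ for $|s_j|\le3\gamma'T$, and $g_j\le Ce^{-c\gamma'^2T}$ for $|s_j|\ge\gamma'T$. This proves (iii). \qed

\section{Proof of Corollary \ref{cor}}

\noindent\textbf{Step 1: The real equation.}
Scale $x$ so that $\alpha=1$, and use the variable $u=e^{ix}U$ of Remark \ref{gauge}. The rest state $0$ is stable since $\beta_0<0$. The state $U=r_2$ becomes a wave train with $k=1$ and $c_g=0$. Its dispersion curves are $-\kappa^2$ and $-\kappa^2+2r_2^2G'(r_2^2)$, with $G'(r_2^2)<0$. So Assumption \ref{A2} holds.

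The front $V(x-ct)$ becomes the defect $e^{i(y+ct)}V(y)$, whose left side is outgoing. After removing the factor $e^{i(y+ct)}$, the linearization splits into the scalar operators
\[
\partial_y^2+c\partial_y+G(V^2)+2V^2G'(V^2)\qquad\text{and}\qquad\partial_y^2+c\partial_y+G(V^2).
\]
Their kernels contain the positive functions $-V'$ and $V$. For small $\eta>0$ their essential spectra in $L^2_\eta$ lie strictly in the left half-plane, since the critical curve has real part $\eta^2-c\eta-\kappa^2$.

By the asymptotics of the eigenvalue equations, every generalized eigenfunction for an eigenvalue with nonnegative real part lies in $L^2$ after multiplication by $e^{cy/2}$. This multiplication makes both operators self-adjoint, with ground states $-e^{cy/2}V'$ and $e^{cy/2}V$. Hence $0$ is the only such eigenvalue, and it is simple for each operator. The spectral mapping theorem for analytic semigroups gives Assumption \ref{A3}. The front and its mirror image therefore form a diverging pattern that satisfies Assumptions \ref{A1}--\ref{A4}.

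By the theorem of Fife and McLeod \cite[Theorem 3.2]{FM}, the real solution with data $U^\circ$ satisfies
\[
U(x,t)-\big[V(x-ct-x_+)+V(-x-ct-x_-)-r_2\big]\to0\qquad\text{uniformly in $x$ as }t\to\infty,
\]
for suitable $x_\pm$. Given a small $\eps$, there is thus a time at which it is $(\eps/2,L\ell)$-close to the pattern, with cores more than $\ell^2$ apart.

\smallskip\noindent\textbf{Step 2: Complex coefficients.}
Assumption \ref{A2} is an open condition. The results of Sections \ref{s3} and \ref{s4} on backgrounds therefore hold for all nearby complex coefficients, with uniform constants, if we use the wave trains of the perturbed equation. Fix $\theta=1/2$ and $\eps\ll\delta^2$ below the resulting uniform threshold.

Bounded solutions depend continuously on the coefficients and the data, in $L^\infty$ and uniformly on bounded sets of data and of times. We can thus choose $\delta'$ so small that three conditions hold.
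\begin{enumerate}
\item[(i)] The perturbed solution is $(\eps,L\ell)$-close at the time found in Step 1.
\item[(ii)] The profiles of perturbed and unperturbed wave trains differ by at most $\eps^2$.
\item[(iii)] Solutions of the two equations with cut-off nonlinearity, which have the same data in the ball fixed in Section \ref{s3}, differ by at most $\eps^2$ over a time $2\tau$.
\end{enumerate}
The proof of Theorem \ref{main} compares $u$ with a defect only through \eqref{tails} and \eqref{linerr}, at the single value $\ell=|\log\eps|$ and over times at most $2\tau$. By (ii) and (iii), these comparisons remain valid for the perturbed solution and the unperturbed fronts, with an additional error $O(e^{-2\ell})$. The proof therefore applies, and the solution is $(\eps^{1/2},L\ell)$-close to the pattern at all later times, with $|\dot\xi_\pm\mp c|\le\eps^{1/2}$. Taking absolute values gives the corollary. \qed

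\end{document}
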